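\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,longtable,enumerate}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ball}{\mathbb B}
\newcommand{\M}{\mathbf M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\ret}{ret}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A Weyl law for Steenrod squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
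The widths attached to the cup powers of the fundamental class $\lambda$ of a space of mod $2$ cycles obey a Weyl law. Liokumovich, Marques and Neves asked for the asymptotics of the widths attached to Steenrod powers. We determine them for every iterated square $\Sq_i^Q\lambda$, in every dimension and codimension, on all ellipsoids and rectangular boxes. The limit is the Weyl limit of the smallest principal section of codimension $i$, so it is not a function of the volume. For curves in the unit ball of $\R^3$, the width of $\Sq_1^Q\lambda$ is asymptotic to $\pi 2^{Q/2}$.
\end{abstract}
\maketitle

\section{Introduction}

Min-max theory attaches a number to each cohomology class of a space of cycles, namely the least maximal mass of a family that detects the class. For mod $2$ hypersurfaces, the cohomology ring is generated by one class $\lambda$, and the numbers attached to its powers form Gromov's volume spectrum \cite{Gr03}. In higher codimension the ring has infinitely many generators, obtained from $\lambda$ by Steenrod squares. In this paper we compute the asymptotics of the numbers attached to iterated squares.

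Cup powers are now well understood. Liokumovich, Marques and Neves \cite{LMN} proved the Weyl law for Euclidean domains in every codimension, and for hypersurfaces in Riemannian manifolds. The remaining Riemannian cases were settled in \cite{GL,St} for curves and recently in \cite{W} in general. The list of questions in the introduction of \cite{LMN} ends by asking for the asymptotic limit of the widths associated with Steenrod powers. To our knowledge, the best published estimates are those of Guth \cite{Gu}. Write $\Sq_i\alpha=\Sq^{d-i}\alpha$ for a class of degree $d$, and $\Sq_i^Q$ for the $Q$-fold iterate. For $k$-cycles in the unit $n$-ball, Guth showed that the min-max value of $\Sq_i^Q\lambda$ lies between
\[
c(n,\eps)(2-\eps)^{\frac{n-k-i}{n-i}Q}\qquad\text{and}\qquad C(n)\,2^{\frac{n-k-i}{n-i}Q}.
\]

We need one definition to state our results; the background is in Section~\ref{sec:background}. For a convex body $\Omega\subset\R^n$, let $\cZ(\Omega)$ be the space of mod $2$ $k$-cycles relative to $\partial\Omega$, with the flat topology, and let $\lambda\in H^{n-k}(\cZ(\Omega))$ be its fundamental class.

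\begin{defin}[{following \cite{LMN}}]\label{def:width}
A \emph{family} is a continuous map $F$ from a finite cubical complex $X$ to $\cZ(\Omega)$ such that $\sup_{x,\xi}\|F(x)\|(B_\rho(\xi)\cap\Int\Omega)\to0$ as $\rho\to0$. The \emph{width} of a class $\theta$ is
\[
\omega(\theta;\Omega):=\inf\Big\{\sup_{x\in X}\M(F(x))\ \Big|\ F\text{ is a family},\ F^*\theta\ne0\Big\},
\]
where $\inf\emptyset=\infty$.
\end{defin}

The Euclidean Weyl law of \cite{LMN} provides constants $a(m,k)\in(0,\infty)$ such that, for convex bodies $\Omega'\subset\R^m$,
\begin{equation}\label{eq:LMN}
\lim_{p\to\infty}p^{-(1-k/m)}\omega(\lambda^p;\Omega')=a(m,k)|\Omega'|^{k/m}.
\end{equation}
If $\Omega\subset\R^n$ is a box with sides $\ell_1\le\dots\le\ell_n$, put $W_m(\Omega):=\ell_1\cdots\ell_m$. If it is an ellipsoid with these semi-axes, put $W_m(\Omega):=|\Ball^m|\ell_1\cdots\ell_m$, where $\Ball^m$ is the unit ball. Our main result is the following.

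\begin{thm}\label{thm:main}
Let $1\le k<m<n$ and $i=n-m$. If $\Omega\subset\R^n$ is an ellipsoid or a box, then
\[
\lim_{Q\to\infty}2^{-Q(1-k/m)}\,\omega(\Sq_i^Q\lambda;\Omega)=a(m,k)\,W_m(\Omega)^{k/m}.
\]
\end{thm}

This covers all indices of interest, since $\Sq_0$ is the cup square, $\Sq_{n-k}\lambda=\lambda$, and $\Sq_i\lambda=0$ for $i>n-k$. In codimension two, the classes $\Sq_1^Q\lambda$ with $Q\ge0$ are all of the generators of the cohomology ring. Chodosh and Mantoulidis \cite{CM} showed that $a(2,1)=\sqrt\pi$, so for curves in the unit ball we obtain
\[
\omega(\Sq_{n-2}^Q\lambda;\Ball^n)=(\pi+o(1))\,2^{Q/2}.
\]

The iteration may also start from any Steenrod power of $\lambda$. From now on $k,m,n,i$ are as in Theorem~\ref{thm:main}, $\Theta$ is a homogeneous element of the mod $2$ Steenrod algebra, and $I^m=[-\frac12,\frac12]^m$.

\begin{thm}\label{thm:general}
Let $a_\Theta:=\sup_{p\ge1}p^{-(1-k/m)}\omega((\Theta\lambda)^p;I^m)\in(0,\infty]$. If $\Omega\subset\R^n$ is an ellipsoid or a box, then
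\[
\lim_{Q\to\infty}2^{-Q(1-k/m)}\,\omega(\Sq_i^Q\Theta\lambda;\Omega)=a_\Theta\,W_m(\Omega)^{k/m}.
\]
\end{thm}

Most of the work lies in the lower bound, which holds more generally. Let $\gamma$ be the probability measure $e^{-\pi|\xi|^2}d\xi$ on $\R^n$.

\begin{thm}\label{thm:lower}
Let $\Phi:\cC\to\Omega$ be a $C^1$ diffeomorphism between convex bodies in $\R^n$, and let $W>0$. Suppose the product of the $m$ smallest singular values of $D\Phi(\xi)$ is at least $We^{-\pi|\xi|^2}$ for all $\xi\in\cC$. Then
\[
\liminf_{Q\to\infty}2^{-Q(1-k/m)}\,\omega(\Sq_i^Q\Theta\lambda;\Omega)\ge(W\gamma(\cC))^{k/m}\,\omega(\Theta\lambda;I^m).
\]
\end{thm}

We do not prove that the limit exists for an arbitrary domain or manifold. We expect that it does, with $W_m$ replaced by the first width of $m$-cycles.

Our argument has parallels with the treatment of time-dependent branched transport by Kitagawa and Mikat \cite{KM}. They handle a whole family of flows at once, by regarding time as one more space direction and by letting only the weights vary on a fixed network. Both ideas have loose analogues here. The class $\Sq_i^Q\lambda$ is a cup power with $i$ time variables turned into space directions, and this gives the upper bound. For the lower bound we lay down networks of tubes that do not depend on the member of the family, and record only where a cycle puts a large weight. The resulting finite description has small enough dimension to force a Steenrod square to vanish.

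Several ingredients are borrowed. Lemma~\ref{lem:guth} is due to Guth \cite{Gu}, who also used suspensions of families for upper bounds. Lemma~\ref{lem:filtration} is a form of the classical behavior of Steenrod squares in spectral sequences \cite{Si}. The use of random simplices is inspired by \cite{Gr10}. The convex partitions come from Gromov's proof of the waist inequality \cite{Gr03}, and the transport of Gaussian measure is used for waists in \cite{Kl,AHK}.

Section~\ref{sec:background} collects the background. Section~\ref{sec:discrete} gives a discrete criterion for an iterated square to vanish, and Section~\ref{sec:tubes} constructs the networks. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, and Theorems~\ref{thm:main} and~\ref{thm:general} in Section~\ref{sec:upper}.

{\small
\begin{longtable}{p{2.2cm}p{9cm}p{2.8cm}}\hline
Notation&Description&Definition\\ \hline
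$\omega(\theta;\Omega)$&Width of the class $\theta$&Definition~\ref{def:width}\\
$\cZ^E(\Omega)$&Relative $k$-cycles of mass at most $E$&Section~\ref{sec:background}\\
$\eta_0$, $\beta$&Small mass threshold; class obtained by removing $i$ variables&\eqref{eq:beta}\\
$\cK$, $Y_K$&A record; the set where it is contained in $K$&Definition~\ref{def:record}\\
$\mu_x$, $G_0$&Mass measure; restriction to a small window&\eqref{eq:window}\\
$r$, $\Lambda$&Mesh of a network; widening factor&Definition~\ref{def:network}\\
$P_v,b_v,A_v$&Convex piece, its barycenter, square root of its covariance&Lemma~\ref{lem:partition}\\ \hline
\end{longtable}}

\section{Notation and Background}\label{sec:background}

All coefficients are in $\Z_2$. We use the space $\cZ(\Omega)$ of \cite[Section 2]{LMN}, with flat metric $\cF$ and mass $\M(T)=\|T\|(\Int\Omega)$. The set $\cZ^E(\Omega):=\{\M\le E\}$ is compact, and $T\mapsto\|T\|(U)$ is lower semicontinuous for open $U\subset\Int\Omega$.

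A Lipschitz map $\psi:(\Omega,\partial\Omega)\to(\Omega',\partial\Omega')$ acts on relative cycles. If $|D\psi|\le L$ on $U=\psi^{-1}(\Int\Omega')$, then
\begin{equation}\label{eq:push}
\M(\psi_\sharp T)\le L^k\|T\|(U).
\end{equation}
By the homotopy formula, $\psi_\sharp T$ is jointly continuous in $T$ and $\psi$, for uniform convergence of $\psi$ with bounded Lipschitz constants. We write $\ret_\Omega$ for the nearest point retraction onto $\Omega$, and $\ret$ for $\ret_{I^n}$. Pushing forward by $\ret_\Omega$ restricts a cycle to $\Omega$.

We use two approximation results from \cite{LMN}.
\begin{enumerate}[(A)]
\item Maps that are continuous in mass are families. Every family is homotopic to such a map, with an arbitrarily small increase in maximal mass (Lemma 2.7 and the proof of Corollary 2.13 there).
\item Let $X$ be a subcomplex of a triadic subdivision of $[0,1]^d$. Suppose a map from its vertices to $\cZ(I^m)$ changes by mass at most $\delta$ along each edge, with $\delta$ small. Then it has a mass continuous extension whose oscillation in mass on each cell is at most $C(d,m)\delta$ (Theorem 2.11 there).
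\end{enumerate}

\subsection{The fundamental class}
We use Alexander--Spanier cohomology \cite[Chapter 6]{Sp}. It agrees with singular cohomology on polyhedra, and on compact pairs it satisfies strong excision and the Vietoris--Begle theorem. It is also continuous: a class that vanishes on a compact set vanishes on a neighborhood of that set.

We recall Almgren's construction of $\lambda$ (\cite{Al}, \cite[Section 2.5]{LMN}). Consider tuples $(T_0,\dots,T_j)$ of cycles with small flat diameter $\delta$, and put $\varphi(T_0)=T_0$. For $1\le j\le n-k$, the isoperimetric inequality inductively gives $(k+j)$-chains $\varphi(T_0,\dots,T_j)$ of mass $O(\delta)$ such that $\varphi$ commutes with $\partial$ modulo $\partial\Omega$. If $\sigma$ is an $(n-k)$-cycle made of such tuples, then $\varphi(\sigma)$ is $\Omega$ or $0$, and $\lambda(\sigma)$ is $1$ or $0$ accordingly. This value vanishes on boundaries and can be computed from any small fillings on any fine cell decomposition. It defines an Alexander--Spanier class, whose pullback by a family is the class used in \cite{LMN}. Pushing forward the fillings shows that $\lambda$ is preserved by $\psi_\sharp$ when $\psi$ has degree one.

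The next lemma turns time variables into space directions. For an $i$-dimensional disc $D$, let $[D]$ be the generator of $H^i(D,\partial D)$.

\begin{lem}\label{lem:time}
Let $\Omega'\subset\R^m$ be a convex body, $D\subset\R^i$ a box, $Y$ a compact metric space, and $G:Y\to\cZ^E(\Omega')$ continuous. Then the map
\[
(Y\times D,Y\times\partial D)\to(\cZ(\Omega'\times D),\{0\}),\qquad(x,t)\mapsto G(x)\times\{t\},
\]
pulls $\lambda$ back to $G^*\lambda\times[D]$.
\end{lem}
\begin{proof}
Every class of $(Y\times D,Y\times\partial D)$ is a product with $[D]$. So it suffices to evaluate on $\sigma\times D$, where $\sigma$ is a fine $(m-k)$-cycle in $Y$. Subdivide $D$ finely, and let $\varphi$ be the fillings for $G$. To a product cell $\sigma'\times\tau$ assign the chain $\varphi(\sigma')\times\tau$. These are small fillings, they vanish over $\partial D$, and their sum is $\varphi(\sigma)\times D$.
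\end{proof}

By continuity, $\lambda$ vanishes on $\cZ^{\eta_0}(I^n)$ for some $\eta_0>0$. Fix a lift $u\in H^{n-k}(\cZ(I^n),\cZ^{\eta_0}(I^n))$ of $\lambda$. Given a compact pair $(\mathcal R,\mathcal L)$, a map
\[
G:(Y\times\mathcal R,Y\times\mathcal L)\to(\cZ(I^n),\cZ^{\eta_0}(I^n)),
\]
and a singular class $e\in H_i(\mathcal R,\mathcal L)$, we define the slant product
\begin{equation}\label{eq:beta}
\beta(G,e):=G^*u/e\in H^{m-k}(Y).
\end{equation}
It is additive in $e$, natural in $Y$, and invariant under homotopies of maps of pairs. When $(\mathcal R,\mathcal L)=(D,\partial D)$ and $e$ is the generator we write $\beta(G)$, so that $G^*u=\beta(G)\times[D]$. Recall that $\Theta$ is additive and that $\Theta(\beta\times[D])=\Theta\beta\times[D]$.

\subsection{Steenrod squares}
We include the short proof of the following lemma.

\begin{lem}[Guth \cite{Gu}]\label{lem:guth}
Let $Y$ be a compact metric space, $\alpha\in H^d(Y)$, and $V\subset Y\times S^i$ a closed set on which the pullback of $\alpha$ vanishes. Suppose that for every $(x,v)$, at least one of $(x,v)$ and $(x,-v)$ lies in $V$. Then $\Sq_i\alpha=0$.
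\end{lem}
\begin{proof}
Put $Y'=Y\times S^i$. As $\alpha$ lifts to $H^d(Y',V)$, its external square \cite{SE} in $H^{2d}(S^i\times_{\Z_2}(Y'\times Y'))$ vanishes on the subspace where one of the two points lies in $V$. The map $([v],x)\mapsto[v,(x,v),(x,-v)]$ sends $\R P^i\times Y$ into this subspace. It pulls the external square back to $\sum_jh^j\times\Sq_j\alpha$, where $h$ generates $H^1(\R P^i)$. Hence the coefficient of $h^i$ is zero.
\end{proof}

\section{Discrete descriptions of families}\label{sec:discrete}

\begin{defin}\label{def:record}
A \emph{record} on a compact metric space $Y$ assigns to each $x\in Y$ a subset $\cK(x)$ of a fixed finite set, in such a way that $\{x\mid s\in\cK(x)\}$ is open for every $s$. For each value $K$ of $\cK$, we define the closed set $Y_K:=\{x\mid\cK(x)\subset K\}$.
\end{defin}

Let $\Delta$ be the simplicial complex whose simplices are the chains $\tau=(K_0\subsetneq\dots\subsetneq K_j)$ of values. Then $\dim\Delta\le\max_x\sharp\cK(x)$. Put $\min\tau=K_0$ and
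\[
\hat Y:=\bigcup_\tau Y_{\min\tau}\times\tau\subset Y\times\Delta,
\]
and let $\hat Y_j$ be the part over the $j$-skeleton $\Delta^{(j)}$. The fiber of $\hat Y\to Y$ over $x$ is a cone with apex $\cK(x)$. Thus $H^*(Y)=H^*(\hat Y)$ by the Vietoris--Begle theorem.

\begin{lem}\label{lem:filtration}
If $\alpha\in H^d(Y)$ vanishes on $\hat Y_i$ and $2^J+i>\dim\Delta$, then $\Sq_i^J\alpha=0$.
\end{lem}
\begin{proof}
We claim that if a class vanishes on $\hat Y_{s-1}$, then its image under $\Sq_i$ vanishes on $\hat Y_{2s-i-1}$. Starting from $s=i+1$, this shows that $\Sq_i^J\alpha$ vanishes on $\hat Y_{2^J+i-1}=\hat Y$.

Give $S^i$ its antipodal cell structure. There is a cellular map $(f_1,f_2):S^i\times\Delta\to\Delta\times\Delta$ which sends $S^i\times\tau$ into $\tau\times\tau$ for every simplex $\tau$ and satisfies $f_2(v,t)=f_1(-v,t)$. It is built by induction over the free orbits of cells, since each $\tau\times\tau$ is contractible. If $t\in\Delta^{(2s-i-1)}$, then $(f_1,f_2)(v,t)$ lies in the $(2s-1)$-skeleton, so one of $f_1(\pm v,t)$ lies in $\Delta^{(s-1)}$. Let
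\[
V:=\{(x,t,v)\in\hat Y_{2s-i-1}\times S^i\mid f_1(v,t)\in\Delta^{(s-1)}\}.
\]
The projection $V\to Y$ factors through $\hat Y_{s-1}$ by $(x,t,v)\mapsto(x,f_1(v,t))$. The claim now follows from Lemma~\ref{lem:guth}.
\end{proof}

We will verify the hypothesis of this lemma with random simplices. Write $\Ball=\Ball^n$, and let $G:Y\times\Ball\to\cZ(I^n)$ be continuous. We regard $G^*\lambda$ as a class on $Y$. Call $(p_0,\dots,p_i)\in\Ball^{i+1}$ \emph{$K$-good} if, for the affine simplex $e=[p_0,\dots,p_i]$,
\[
G(Y_K\times\partial e)\subset\cZ^{\eta_0}(I^n)\qquad\text{and}\qquad\Theta\beta(G,e)=0\ \text{ in }H^*(Y_K).
\]

\begin{prop}\label{prop:random}
There is $\delta_*=\delta_*(i)>0$ with the following property. Suppose $\sharp\cK(x)\le2^J$ for all $x$. Suppose also that for each value $K$, all tuples outside a Borel set $\mathcal B_K\subset\Ball^{i+1}$ of normalized volume at most $\delta_*$ are $K$-good. Then $\Sq_i^J\Theta G^*\lambda=0$.
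\end{prop}
\begin{proof}
If $K\subset K'$, then $K'$-good tuples are $K$-good. Replacing $\mathcal B_K$ by $\bigcap_{K'\supset K}\mathcal B_{K'}$, we may assume that $\mathcal B_K$ increases with $K$. Let $f_K(p_0,\dots,p_j)$ be the probability that a uniformly random completion of $(p_0,\dots,p_j)$ lies in $\mathcal B_K$. Set $\delta_{-1}=\delta_*$ and $\delta_j=2(j+1)!\,\delta_{j-1}$, with $\delta_*$ so small that $\delta_i<1$.

By induction on $\dim\tau\le i$, we choose points $p_\tau\in\Ball$ such that
\[
f_{\min\tau_j}(p_{\tau_0},\dots,p_{\tau_j})\le\delta_j
\]
for every flag $\tau_0\subset\dots\subset\tau_j$ with $\dim\tau_l=l$. Indeed, a $j$-simplex $\tau$ ends $(j+1)!$ flags. For each of them $f_{\min\tau}(p_{\tau_0},\dots,p_{\tau_{j-1}})\le\delta_{j-1}$, because $\min\tau\subset\min\tau_{j-1}$. By Markov's inequality, at least half of all points $p_\tau$ work for every flag.

Let $g:\Delta^{(i)}\to\Ball$ be affine on the barycentric subdivision and send the barycenter of $\tau$ to $p_\tau$. A flag with $j=i$ gives a $(\min\tau_i)$-good tuple. A flag with $j<i$ gives a proper face of a $(\min\tau_j)$-good tuple. Hence $\hat G(x,t):=G(x,g(t))$ sends $\hat Y_{i-1}$ into $\cZ^{\eta_0}(I^n)$, and
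\[
\hat G^*u\in H^*(\hat Y_i,\hat Y_{i-1})=\bigoplus_{\dim\tau=i}H^{*-i}(Y_{\min\tau}).
\]
Its $\tau$-component is the sum of the classes $\beta(G,e)$ over the flags ending in $\tau$. Therefore $\Theta\hat G^*u=0$, and so $\Theta G^*\lambda$ vanishes on $\hat Y_i$. Apply Lemma~\ref{lem:filtration}.
\end{proof}

\section{Networks of tubes}\label{sec:tubes}

\subsection{A single cell}
We first prove an approximate converse to Lemma~\ref{lem:time}. Use coordinates $(y,z)\in\R^m\times\R^i$, and let
\[
N:=I^m\times[-2,2]^i,\qquad N':=\Int N\cap\{|z|_\infty>\tfrac12\},\qquad D:=[-1,1]^i.
\]
For $t\in D$ define $\psi_t:N\to I^n$ by $\psi_t(y,z)=\ret(y,z-t)$. If $t\in\partial D$, then $\M((\psi_t)_\sharp T)\le\|T\|(N')$.

\begin{lem}\label{lem:cell}
For every $0<w<\omega(\Theta\lambda;I^m)$ there is $\eta\in(0,\eta_0/2)$ with the following property. Let $G:X\to\cZ(N)$ be a mass continuous family, and put
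\[
X':=\{x\mid\M(G(x))\le w,\ \|G(x)\|(N')\le\eta\}.
\]
Then the class $\beta\in H^{m-k}(X')$ of the map $(x,t)\mapsto(\psi_t)_\sharp G(x)$ satisfies $\Theta\beta=0$.
\end{lem}
\begin{proof}
Fix $w<w'<w''<\omega(\Theta\lambda;I^m)$, and let $\cA_\eta:=\{T\in\cZ^{w'}(N)\mid\|T\|(N')\le\eta\}$. These compact sets decrease to $\cA_0$. The class $\beta$ is pulled back from a class on $\cA_{\eta_0}$, which we also call $\beta$.

Given $T\in\cA_\eta$, choose $\rho\in(1,\frac32)$ such that the slice of $T$ by $\{|z|_\infty=\rho\}$ has mass at most $2\eta$ in $\Int N$. Project $T\llcorner\{|z|_\infty<\rho\}$ to $I^m$. The boundary of the result is a relative cycle of mass at most $2\eta$. Adding a filling of mass at most $C\eta$ gives $T^\flat\in\cZ(I^m)$. Changing $\rho$ changes the projection by mass at most $\eta$. Thus for $T,S\in\cA_\eta$,
\begin{equation}\label{eq:flat}
\begin{gathered}
\M(T^\flat)\le w'+C\eta,\qquad\M(T^\flat-S^\flat)\le\M(T-S)+C\eta,\\
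\cF(T^\flat-S^\flat)\le C(\cF(T-S)+\eta).
\end{gathered}
\end{equation}
For the last inequality, one slices the $(k+1)$-chain in the definition of $\cF(T-S)$. In particular $T\mapsto T^\flat$ is well defined and continuous on $\cA_0$.

On $\cA_0$, the class $\beta$ is the pullback of $\lambda$ by $T\mapsto T^\flat$. To see this, precompose $\psi_t$ with the map that acts on each $z_l$ by the piecewise linear function equal to $sz_l$ on $[-\frac12,\frac12]$ and fixing $\pm2$. As $s$ decreases from $1$ to $0$, the resulting cycles remain zero for $t\in\partial D$. At $s=0$ they equal $\ret_\sharp(T^\flat\times\{-t\})$, and Lemma~\ref{lem:time} applies. By continuity, $\beta$ and $\lambda$ agree on a neighborhood $\mathcal U$ of $\{(T,T^\flat)\mid T\in\cA_0\}$ in $\cA_{\eta_0}\times\cZ^{w''}(I^m)$.

Now suppose $\Theta\beta\ne0$ on $X'$, and let $d$ be its degree. By mass continuity, $X'$ lies in a polyhedron that $G$ maps into $\cA_{2\eta}$. The class $\Theta\beta$ is nonzero on the $d$-skeleton of this polyhedron. Embed that skeleton piecewise linearly in $(0,1)^{2d+1}$, and take a triadic cubical neighborhood $X''$ with a retraction $f$ onto it. Then $\Theta(Gf)^*\beta\ne0$.

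Subdivide $X''$ until $Gf$ oscillates by at most $\eta$ in mass on each cell. By \eqref{eq:flat} and (B), the map $x\mapsto G(f(x))^\flat$ on the vertices extends to a mass continuous family $G'$ with oscillation at most $C(d,n)\eta$ on each cell. If $\eta$ is small, independently of $G$, then $G'$ takes values in $\cZ^{w''}(I^m)$ and $(Gf,G')$ takes values in $\mathcal U$. Hence $G'^*\Theta\lambda=\Theta(Gf)^*\beta\ne0$, which contradicts $w''<\omega(\Theta\lambda;I^m)$.
\end{proof}

\subsection{Construction of the network}
Our tubes are thickened $i$-planes. Each is divided into cells and is much wider near the boundaries of its cells. Different tubes widen at different places, so that little room is lost.

\begin{defin}\label{def:network}
Given $\eps\in(0,1)$ and $\Lambda\ge1$, fix an integer $B\ge i\Lambda/\eps$. For $\mathbf j\in\{1,\dots,B\}^m$, choose smooth $1$-periodic functions $\phi_{\mathbf j}:\R\to[0,1]$ with disjoint supports, with $\phi_{\mathbf j}=1$ near some point $t_{\mathbf j}$. For $H$ large, $1\le l\le m$ and $1\le s\le B$, put
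\[
\chi_{\mathbf j}(z):=\sum_{l'=1}^i\phi_{\mathbf j}(z_{l'}/H),\qquad d_{l,s}(z):=1+\Lambda\sum_{\mathbf j:\,j_l=s}\chi_{\mathbf j}(z).
\]
Then $\sum_sd_{l,s}\le B+i\Lambda\le(1+\eps)B$. Place intervals of lengths $d_{l,1}(z),\dots,d_{l,B}(z)$ end to end starting from $0$, and let $c_{l,s}(z)$ be their midpoints. The \emph{tube} with index $\mathbf j$ is
\[
\{(y,z)\mid|y_l-c_{l,j_l}(z)|<\tfrac12d_{l,j_l}(z)\text{ for }l=1,\dots,m\}.
\]
Its \emph{core} is the graph $y_l=c_{l,j_l}(z)$. Its \emph{cells} are the cubes into which the hyperplanes $z_{l'}\in H(t_{\mathbf j}+\Z)$ divide $\R^i$. We fix $H\ge2\Lambda$ so large that $|\nabla c_{l,s}|,|\nabla d_{l,s}|\le1/\Lambda$, and that $\chi_{\mathbf j}\ge1$ within $\ell^\infty$-distance $\Lambda$ of these hyperplanes.

Translating these tubes by $(1+\eps)B\Z^m$ and dilating by $r$ gives the \emph{network of mesh $r$}. Its tubes are disjoint. Divide each period cube in $\R^m$ into $B^m$ cubes of side $(1+\eps)r$, and assign one to each of its tubes. We call this cube the \emph{label} of the tube.
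\end{defin}

Now let $\Phi:\cC\to\Omega$ be as in Theorem~\ref{thm:lower}. Constants $c_0,C_0>0$ depend only on $n,\cC,\Phi$, and may change from line to line. We identify $\Omega$ with $\cC$ equipped with the pulled back metric $g$. Let $F:X\to\cZ(\cC)$ be a mass continuous family, and let $\mu_x$ be the mass measure of $F(x)$ for $g$.

Given $b\in\cC$ and an $i$-dimensional subspace $L$, \emph{adapted coordinates} are positively oriented linear coordinates $(y,z)$ of the following kind. The map $z$ is the Euclidean orthogonal projection to $L\cong\R^i$. The map $y$ has kernel $L$ and identifies $\R^n/L$, with the quotient metric of $g(b)$, with $\R^m$. Such coordinates are $C_0$-bi-Lipschitz. The Jacobian of $y$ on $L^\perp$ is $|\det D\Phi(b)|$ divided by the Jacobian of $D\Phi(b)$ on $L$, so
\begin{equation}\label{eq:jac}
\operatorname{Jac}(y|_{L^\perp})\ge We^{-\pi|b|^2}.
\end{equation}

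We observe the family through windows of side $R:=c_0\Lambda r$. Here $c_0$ is fixed so that the map $\xi\mapsto\xi/R$, with its source in any adapted coordinates, has all singular values at least $4n/(\Lambda r)$. On the convex set $\cC_R:=\{\xi\mid\xi+RI^n\subset\cC\}$ define
\begin{equation}\label{eq:window}
G_0(x,\xi):=\big(\ret((\,\cdot-\xi)/R)\big)_\sharp F(x)\in\cZ(I^n).
\end{equation}
Then $G_0^*\lambda=F^*\lambda$.

\begin{lem}\label{lem:tube}
Let $0<w<\omega(\Theta\lambda;I^m)$, let $\Lambda$ be large in terms of $\eps,w,\Theta,\Phi$, and put $\kappa:=wr^k(1+2\eps)^{-k}$. Consider a network of mesh $r$ in adapted coordinates, and a cell $e$ of one of its tubes. Let $T$ be the part of the tube over the open $\Lambda r$-neighborhood of $e$ in the $\ell^\infty$ norm, and let $\hat e$ be the part of the core over $e$. Suppose $T\subset\cC$ is at distance at least $C_0\Lambda r$ from $\partial\cC$, and $|dy|_g\le1+\eps$ on $T$.

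Then on $X':=\{x\mid\mu_x(T)\le\kappa\}$ we have
\[
G_0(X'\times\partial\hat e)\subset\cZ^{\eta_0}(I^n)\qquad\text{and}\qquad\Theta\beta(G_0,\hat e)=0.
\]
\end{lem}
\begin{proof}
Write $c_l(z)$ and $d_l(z)$ for the center and widths of the dilated tube. Let $T'\subset T$ be the part within $\ell^\infty$-distance $\Lambda r$ of $\partial e$ in the variable $z$. Then $d_l\ge r$ on $T$ and $d_l\ge\Lambda r$ on $T'$.

Define $h:\R^i\to\R^i$ coordinatewise as follows. If $e$ has side $[s_0,s_1]$, use the increasing function that sends $s_0,s_1$ to $-1,1$, is affine on $[s_0+\Lambda r/2,s_1-\Lambda r/2]$, and has slope $1/(\Lambda r)$ elsewhere. All slopes are at most $1/(\Lambda r)$. Put
\[
\Psi(y,z):=\Big(\Big(\frac{y_l-c_l(z)}{d_l(z)}\Big)_{l\le m},\ h(z)\Big).
\]
Then $\Psi^{-1}(\Int N)=T$ and $\Psi^{-1}(N')\subset T'$. For large $\Lambda$,
\[
|D\Psi|_g\le\frac{1+\eps+C_0/\Lambda}{r}\le\frac{1+2\eps}{r}\ \text{ on }T,\qquad|D\Psi|_g\le\frac{C_0}{\Lambda r}\ \text{ on }T'.
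\]
For $x\in X'$, the cycle $(\ret_N\circ\Psi)_\sharp F(x)$ therefore has mass at most $w$, and mass at most $C_0w\Lambda^{-k}\le\eta$ in $N'$. By Lemma~\ref{lem:cell}, $\Theta\beta=0$ for the push-forwards of $F(x)$ by the maps $\ret\circ(\Psi-(0,h(t)))$, $t\in e$.

It remains to deform the window at the core point $(c(t),t)$ into this map. We do so in three stages, always composing with $\ret$.
\begin{enumerate}[(1)]
\item Using the polar decomposition, deform the linear part of the window map to $\frac{4n}{\Lambda r}\mathrm{Id}$, keeping its singular values between $4n/(\Lambda r)$ and $C_0/(\Lambda r)$.
\item Deform the first $m$ components linearly to those of $\Psi$.
\item Deform the last $i$ components linearly to $h(z)-h(t)$.
\end{enumerate}
Throughout, the preimage of $\Int I^n$ lies within $C_0\Lambda r$ of $T$, so the maps act on relative cycles.

For $t\in\partial e$ this preimage lies in $T'$. In stage (1), it is within $\Lambda r/8$ of $(c(t),t)$. In stages (2) and (3) we argue coordinate by coordinate: if a convex combination of two numbers has modulus less than $\frac12$, so does one of them. The derivatives of the maps on $T'$ are at most $C_0/(\Lambda r)$. By \eqref{eq:push}, the cycles over $X'\times\partial e$ have mass at most $C_0w\Lambda^{-k}\le\eta_0$ during the whole deformation. It is thus a homotopy of maps of pairs, and it preserves $\beta$.
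\end{proof}

\section{The lower bound}\label{sec:lower}

\subsection{Convex partitions}
A network has a preferred direction $L$. To obtain one, we cut $\cC$ into pieces that are close to $i$-planes.

\begin{lem}\label{lem:partition}
For every $\delta>0$ there are $J\ge1$ and convex bodies $P_{v_1\dots v_j}$, $0\le j\le J$, depending continuously on $v_1,\dots,v_j\in S^i$, with the following properties.
\begin{enumerate}[(i)]
\item $P_\emptyset=\cC$, and a hyperplane cuts $P_{v_1\dots v_{j-1}}$ into the two pieces $P_{v_1\dots v_{j-1},\pm v_j}$, which have equal $\gamma$-measure.
\item For $v\in\cV:=(S^i)^J$, let $b_v$ and $A_v^2$ be the barycenter and covariance of the normalized restriction of $\gamma$ to $P_v$. Let $0<s_1\le\dots\le s_n$ be the eigenvalues of $A_v$. Then
\[
b_v+c_0A_v\Ball\subset P_v\subset b_v+C_0A_v\Ball,\qquad\det A_v\ge c_02^{-J},\qquad s_m\le\delta.
\]
\item For every $v\in\cV$ and every $i$-dimensional subspace $L$,
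\[
\int_{P_v\cap(b_v+L^\perp)}e^{-\pi|\xi|^2}d\cH^m\ge\gamma(P_v).
\]
\end{enumerate}
\end{lem}
\begin{proof}
For each coordinate $(i+1)$-plane $L'$ in turn, make $J_0$ consecutive bisections whose normals $v_j$ range over the unit sphere of $L'$. The bisecting hyperplane with a given normal is unique, which gives continuity and (i).

For the inclusions in (ii), apply an affine map so that $\Ball\subset P_v\subset n\Ball$. The density of the measure is then between $c_0$ and $C_0$. So the barycenter is at distance at least $c_0$ from the boundary, and the covariance is between $c_0$ and $C_0$. The inclusions are affinely invariant, and they imply the bound on $\det A_v$.

Let $P$ and $P'$ be a piece before and after the $J_0$ cuts belonging to $L'$. Suppose the projection of $P'$ to $L'$ contains a ball of radius $\delta'$ about the image of some $\xi\in P'$. Then $P'$ contains the copy of $P$ contracted towards $\xi$ by the factor $\delta'/\operatorname{diam}\cC$. Hence $2^{-J_0}\ge c_0\delta'^n$. On the other hand, $P_v$ contains an $(i+1)$-disc of radius $c_0s_m$. By the Cauchy--Binet formula, its projection to some $L'$ contains a ball of comparable radius. Thus $s_m\le C_02^{-J_0/n}\le\delta$ for large $J_0$.

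For (iii), let $f$ be the density of the projection to $L$ of the normalized measure, translated to have mean zero. By Pr\'ekopa's theorem \cite{Pr}, $h(z):=f(z)e^{\pi|z|^2}$ is log-concave. Jensen's inequality gives $\log f(0)=\log h(0)\ge\int f\log h$. The last integral is a relative entropy, so it is nonnegative. Thus $f(0)\ge1$, which is (iii).
\end{proof}

\subsection{Choice of parameters}
We will record two kinds of information about a cycle: its heavy tubes and its heavy windows. The number of heavy tubes determines the constant in Theorem~\ref{thm:lower}, so they must be counted without loss. Windows are much larger than tubes, so few of them are heavy. Thin pieces then ensure that the boundary of a random simplex avoids the heavy windows.

Fix $\zeta\in(0,1)$ and $0<w<\omega(\Theta\lambda;I^m)$. We choose the remaining parameters in the following order.
\begin{enumerate}[(1)]
\item Choose $\eps$ so that
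\begin{equation}\label{eq:eps}
(1-\zeta)(1+2\eps)^{k+m}(1-\eps)^{-m-2}\le1-\zeta/2.
\end{equation}
\item Choose $\eps'>0$ small in terms of $\eps$ and $\Phi$.
\item Choose $\Lambda$ large, and $B,H$ as in Definition~\ref{def:network}. Constants $C_1$ may depend on everything chosen so far, but on nothing below.
\item Choose $\delta\le\eps'$ small, and $J$ as in Lemma~\ref{lem:partition}.
\item Let $Q$ be large, and put
\[
r:=(W\gamma(\cC)2^{-Q})^{1/m},\qquad E:=(1-\zeta)\,w\,2^Qr^k.
\]
\end{enumerate}

\subsection{Vanishing of the iterated square}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $F$ be a mass continuous family with $\mu_x(\Int\cC)\le E$ for all $x$. We show that $\Sq_i^Q\Theta F^*\lambda=0$ once $Q$ is large, independently of $F$. By (A), this gives $\omega(\Sq_i^Q\Theta\lambda;\Omega)\ge E$. The theorem follows by letting $\zeta\to0$ and $w\to\omega(\Theta\lambda;I^m)$.

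\smallskip
\emph{Step 1: reduction to thin pieces.} Consider the compact sets
\[
Y^j:=\{(x,v_1,\dots,v_j)\mid\mu_x(\Int P_{v_1\dots v_j})\le2^{-j}E\},\qquad Y^0=X.
\]
By Lemma~\ref{lem:partition}(i), Lemma~\ref{lem:guth} applies to $Y^{j-1}$ with $V=Y^j\cap(Y^{j-1}\times S^i)$. So if a class from $X$ vanishes on $Y^j$, its image under $\Sq_i$ vanishes on $Y^{j-1}$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
\Sq_i^{Q-J}\Theta F^*\lambda=0\quad\text{on }Y:=Y^J\subset X\times\cV.
\end{equation}
We will apply Proposition~\ref{prop:random} to
\[
G((x,v),p):=G_0(x,b_v+\eps'A_vp),\qquad p\in\Ball.
\]

\smallskip
\emph{Step 2: the networks.} Where $s_{m+1}>\sqrt\delta/2$ we have $s_{m+1}>s_m$. On this open subset of $\cV$, the span $L_v$ of the top $i$ eigenvectors of $A_v$ is continuous, and $P_v$ lies within $C_0\delta<1$ of $b_v+L_v$.

Since $\dim\cV=iJ$, we can choose finitely many continuous functions $f_q\ge0$, supported in this subset, such that:
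\begin{itemize}
\item $\sum_qf_q=1$ wherever $s_{m+1}\ge\sqrt\delta$;
\item at most $iJ+1$ of them are positive at any point;
\item $b_v$, $A_v$ and the projection onto $L_v$ vary by less than $r$ on each support.
\end{itemize}
Pick $v_q$ in the support of $f_q$, and take a network of mesh $r$ in coordinates $(y_q,z_q)$ adapted to $b_{v_q}$ and $L_{v_q}$. In each tube keep only the cells that meet $z_q(b_{v_q}+2\eps'A_{v_q}\Ball)$, and truncate the tube to the open $\Lambda r$-neighborhood of these cells.

Call a tube of the $q$-th network \emph{active at $v$} if $f_q(v)>0$ and its closure lies in the intersection of $\Int P_v$ with the shell
\[
\Big\{\xi\ \Big|\ \sum_{q'<q}f_{q'}(v)<\dist(\xi,b_v+L_v)<\sum_{q'\le q}f_{q'}(v)\Big\}.
\]
This is an open condition on $v$, and only finitely many tubes are ever active. The tubes active at $v$ are pairwise disjoint. Each of them lies within $C_0\eps'$ of $b_{v_q}$, so $|dy_q|_g\le1+\eps$ on it.

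\smallskip
\emph{Step 3: the record.} For $o\in R\Z^n$, let $U_o$ be the open cube of side $2R$ centered at $o$. The interior of each window lies in $U_o$ for a nearest lattice point $o$. Fix $c_0$ so that, by \eqref{eq:push}, the bound $\mu_x(U_o)\le c_0\eta_0R^k$ implies $\M(G_0(x,\xi))\le\eta_0$ for such a window.

Take a finite open cover of $\cV$ of multiplicity at most $iJ+1$ and very small mesh. Let $\cK(x,v)$ consist of
\begin{itemize}
\item the tubes $T$ that are active at $v$ and have $\mu_x(T)>\kappa$;
\item the lattice points $o$ with $\mu_x(U_o\cap\Int P_v)>c_0\eta_0R^k$;
\item the members of the cover that contain $v$.
\end{itemize}
These are open conditions, so $\cK$ is a record on $Y$. The number of tubes in it is at most
\begin{equation}\label{eq:count}
2^{-J}E/\kappa=(1-\zeta)(1+2\eps)^k2^{Q-J}\le(1-\zeta/2)2^{Q-J}.
\end{equation}
The cubes $U_o$ overlap at most $2^n$ times, so the number of lattice points in it is at most $C_0w\eta_0^{-1}\Lambda^{-k}2^{Q-J}$. This is at most $(\zeta/4)2^{Q-J}$ for large $\Lambda$. Hence $\sharp\cK\le2^{Q-J}$ for large $Q$.

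Fix a value $K=\cK(x_0,v_0)$. If $(x,v)\in Y_K$, then $v$ and $v_0$ lie in a common member of the cover. By the Lebesgue number lemma, a small enough mesh therefore guarantees a point $v_K\in\cV$ with the following properties for all $(x,v)\in Y_K$. Every tube active at $v_K$ is active at $v$, and $b_v,A_v,P_v$ are within $r$ of their values $b,A,P$ at $v_K$. We draw two conclusions.
\begin{enumerate}[(a)]
\item If a tube $T\notin K$ is active at $v_K$, then $\mu_x(T)\le\kappa$ on $Y_K$.
\item Let $\mathcal L\subset\cC_R$ be the set of $\xi$ with $\M(G_0(x,\xi))\le\eta_0$ for all $(x,v)\in Y_K$. Then $\mathcal L$ contains each point of $P$ at distance more than $C_1r$ from $\partial P$ and from the lattice points in $K$.
\end{enumerate}

Let $p_0,\dots,p_i$ be independent uniform points of $\Ball$, and let $e$ be the simplex with vertices $b+\eps'Ap_j$. By a straight line homotopy, the tuple is $K$-good provided that
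\begin{equation}\label{eq:good}
\text{the $2r$-neighborhood of $\partial e$ lies in $\mathcal L$,\quad and\quad}\Theta\beta(G_0,e)=0\text{ on }Y_K.
\end{equation}
We show that \eqref{eq:good} fails with probability at most $C_1\sqrt\delta$. For small $\delta$ this is at most $\delta_*$, and Proposition~\ref{prop:random} then gives \eqref{eq:goal}.

Below, $\rho=C_1r$ for a fixed large constant $C_1$, and $s_1,\dots,s_n$ are the eigenvalues of $A$. Note that $2^Q\rho^m\le C_1$, and that $\rho/s_1\to0$ uniformly as $Q\to\infty$.

\smallskip
\emph{Step 4: the case $s_{m+1}<\sqrt\delta$.} The simplex $[p_0,\dots,p_i]$ meets a given ball of radius $\rho'\le1$ with probability at most $C_0\rho'^m$. Indeed, a fixed convex combination of the $p_j$ has bounded density, and the standard simplex has a $\rho'$-net with $C_0\rho'^{-i}$ points.

The preimage of a $\rho$-ball under $p\mapsto b+\eps'Ap$ is covered by $C_0\prod_{j\le m}(s_m/s_j)$ balls of radius $\rho/(\eps's_m)$. So $e$ meets a given $\rho$-ball with probability at most
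\[
\frac{C_1\rho^m}{s_1\cdots s_m}\le C_1\rho^m2^J\sqrt\delta.
\]
There are at most $2^{Q-J}$ lattice points in $K$. Outside an event of probability $C_1\sqrt\delta$, the $2r$-neighborhood of the whole simplex $e$ therefore lies in $\mathcal L$, by (b). Then $\beta(G_0,e)=0$, and \eqref{eq:good} holds.

\smallskip
\emph{Step 5: the case $s_{m+1}\ge\sqrt\delta$.} Let $L=L_{v_K}$, with orthogonal projection $\pi_L$. Put
\[
S:=P\cap(b+L^\perp),\qquad S':=b+(1-\eps)(S-b).
\]
Convexity and Lemma~\ref{lem:partition}(ii) give $S'+3\eps'A\Ball\subset P$. Also $\pi_LA\Ball\subset A\Ball$. Since $S$ has diameter at most $C_0\delta$, Lemma~\ref{lem:partition}(iii) gives
\begin{equation}\label{eq:section}
e^{-\pi|b|^2}\cH^m(S')\ge(1-\eps)^{m+1}2^{-J}\gamma(\cC).
\end{equation}

Choose $\xi_*\in S'$ uniformly and independently of the $p_j$. It almost surely lies in one of the shells at $v_K$, say the $q$-th. Let $T_*$ be the tube of the $q$-th network whose label contains $y_q(\xi_*)$. This tube lies within $C_1r$ of $\xi_*+2\eps'\pi_LA\Ball$. It is therefore active at $v_K$, unless $\xi_*$ is within $C_1r$ of the boundary of one of the at most $iJ+1$ nonempty shells. The probability of this exception tends to zero uniformly as $Q\to\infty$.

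For large $Q$, the Jacobian of $y_q$ on $L^\perp$ is at least $(1-\eps)We^{-\pi|b|^2}$, by \eqref{eq:jac}. With \eqref{eq:section}, this shows that $T_*$ equals any given tube with probability at most
\[
\frac{(1+\eps)^mr^m}{(1-\eps)^{m+2}W2^{-J}\gamma(\cC)}=\frac{(1+\eps)^m}{(1-\eps)^{m+2}}\,2^{J-Q}.
\]
By the equality in \eqref{eq:count} and by \eqref{eq:eps}, $T_*\in K$ with probability at most $1-\zeta/2$. Thus for large $Q$,
\begin{equation}\label{eq:light}
\mathbb P(T_*\text{ is active at }v_K\text{ and }T_*\notin K)\ge\zeta/3.
\end{equation}

We next move $\partial e$ to this tube. Put $\bar\xi:=\xi_*+\pi_L(\xi-b)$, and let $\Sigma$ be the union of the segments $[\xi,\bar\xi]$ for $\xi\in\partial e$. Then $\Sigma\subset S'+\eps'A\Ball$.

For fixed barycentric coordinates of $\xi$ and fixed $t\in[0,1]$, the random point $(1-t)\xi+t\bar\xi$ has density at most $C_1/\det A\le C_12^J$. If $t\le\frac12$, this follows by conditioning on $\xi_*$, since $\xi$ satisfies the same bound. If $t\ge\frac12$, the $L$-component has density at most $C_1/(s_{m+1}\cdots s_n)$. Conditionally on $\xi$, the $L^\perp$-component then has density at most $2^m/\cH^m(S')\le C_1/(s_1\cdots s_m)$.

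The segments have length at most $C_0\delta$. So $\Sigma$ has a $\rho$-net consisting of $C_1\delta\rho^{-i}$ points with fixed parameters. The probability that $\Sigma$ comes within $\rho$ of a lattice point of $K$ is thus at most
\[
2^{Q-J}\cdot C_1\delta\rho^{-i}\cdot2^J\rho^n\le C_1\delta.
\]
By Markov's inequality and \eqref{eq:light}, for all tuples $(p_0,\dots,p_i)$ outside an event of probability $C_1\delta$ we can choose $\xi_*$ so that $\Sigma$ avoids these $\rho$-balls, $T_*$ is active at $v_K$, and $T_*\notin K$.

Fix such a choice. Move $e$ along the segments $[\xi,\bar\xi]$. Then move it to the core of $T_*$, keeping the coordinate $z_q$ fixed. Finally, apply cellular approximation in the core. The last two moves have length at most $C_1r$, with a constant independent of the one defining $\rho$. By (b), the boundary stays in $\mathcal L$ throughout, together with its $2r$-neighborhood. Hence in $H_i(\cC_R,\mathcal L)$ the class of $e$ is a sum of cells of the core of $T_*$, all of which were kept in Step 2. By (a) and Lemma~\ref{lem:tube}, $\Theta\beta$ vanishes on $Y_K$ for each of these cells. Since $\beta$ and $\Theta$ are additive, \eqref{eq:good} follows.
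\end{proof}

\section{Comparison with the volume spectrum}\label{sec:upper}

It remains to match the lower bound with the Weyl law in dimension $m$. Let $d=\deg\Theta+m-k$, and put
\[
\Theta_Q:=\Sq^{2^{Q-1}d}\cdots\Sq^{2d}\Sq^d\Theta.
\]
For $k$-cycles in dimension $n$ we have $\Theta_Q\lambda=\Sq_i^Q\Theta\lambda$. For $k$-cycles in dimension $m$ we have $\Theta_Q\lambda=(\Theta\lambda)^{2^Q}$.

\begin{lem}\label{lem:upper}
If $\Omega'$ is an orthogonal projection of the convex body $\Omega\subset\R^n$ to an $m$-plane, then
\[
\omega(\Sq_i^Q\Theta\lambda;\Omega)\le\omega((\Theta\lambda)^{2^Q};\Omega').
\]
\end{lem}
\begin{proof}
Choose a box $D\subset\R^i$ with $\Omega\subset\Omega'\times D$, and let $G:X\to\cZ(\Omega')$ be a family with $G^*\Theta_Q\lambda\ne0$. The map $(x,t)\mapsto(\ret_\Omega)_\sharp(G(x)\times\{t\})$ vanishes on $X\times\partial D$. It defines a family on $X\times S^i$ with no larger mass. By Lemma~\ref{lem:time}, this family pulls $\Theta_Q\lambda$ back to $G^*\Theta_Q\lambda\times[S^i]\ne0$.
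\end{proof}

The packing argument of \cite{LMN} applies to the powers of $\Theta\lambda$. We recall it briefly.

\begin{lem}\label{lem:weyl}
For every convex body $\Omega'\subset\R^m$,
\[
\lim_{p\to\infty}p^{-(1-k/m)}\omega((\Theta\lambda)^p;\Omega')=a_\Theta|\Omega'|^{k/m}.
\]
\end{lem}
\begin{proof}
Write $\omega_p(\Omega')$ for the width in question. It is nondecreasing in $p$. If $\Omega_j\subset\Omega'$ are finitely many convex bodies with disjoint interiors, then
\begin{equation}\label{eq:LS}
\omega_{\sum p_j}(\Omega')\ge\sum\omega_{p_j}(\Omega_j).
\end{equation}
Indeed, take $w_j<\omega_{p_j}(\Omega_j)$ and a mass continuous family of mass at most $\sum w_j$. Its domain is covered by the sets where the mass in $\Int\Omega_j$ is at most $w_j$. The class $(\Theta\lambda)^{p_j}$ vanishes near the $j$-th set, so the product of these classes vanishes.

Fix $p_0$. As $p\to\infty$, the body $\Omega'$ contains $\lfloor p/p_0\rfloor$ disjoint cubes of volume $(1-o(1))|\Omega'|p_0/p$. By \eqref{eq:LS} and scaling, the lower limit is at least $a_\Theta|\Omega'|^{k/m}$. This proves the lemma for cubes, and in general if $a_\Theta=\infty$.

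Otherwise, place $\Omega'$ in a cube $\Omega_0$, and fill almost all of $\Omega_0\setminus\Omega'$ with finitely many cubes $\Omega_j$. Apply \eqref{eq:LS} in $\Omega_0$, giving exponent $p$ to $\Omega'$ and $\lfloor p|\Omega_j|/|\Omega'|\rfloor$ to $\Omega_j$. We obtain
\[
\limsup_{p\to\infty}(p/|\Omega'|)^{-(1-k/m)}\omega_p(\Omega')\le a_\Theta\Big(|\Omega_0|-\sum_{j\ge1}|\Omega_j|\Big),
\]
and the right side can be made arbitrarily close to $a_\Theta|\Omega'|$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
The projection of $\Omega$ to its $m$ shortest axes has volume $W_m(\Omega)$. Lemmas~\ref{lem:upper} and~\ref{lem:weyl} therefore give the upper bound in Theorem~\ref{thm:general}.

For the lower bound, we check that Theorem~\ref{thm:lower} applies with $W=W_m(\Omega)$ and $\gamma(\cC)$ arbitrarily close to $1$. For the box $\prod_j[0,\ell_j]$, take $\cC=[-t_0,t_0]^n$ with $t_0$ large, and
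\[
\Phi_j(\xi):=\ell_j\int_{-t_0}^{\xi_j}e^{-\pi s^2}ds\Big/\int_{-t_0}^{t_0}e^{-\pi s^2}ds.
\]
The singular values are at least $\ell_je^{-\pi\xi_j^2}$. So the product of any $m$ of them is at least $\ell_1\cdots\ell_me^{-\pi|\xi|^2}$.

For the unit ball, take $\cC=t_0\Ball$ and $\Phi(\xi)=\varrho(|\xi|)\xi/|\xi|$, where
\[
\varrho(t)^m=\frac{\Gamma(t)}{\Gamma(t_0)},\qquad\Gamma(t):=\int_{t\Ball^m}e^{-\pi|y|^2}dy.
\]
The quotient $\varrho(t)/t$ is a smooth positive function of $t^2$, and
\[
\varrho'(t)\Big(\frac{\varrho(t)}t\Big)^{m-1}=\frac{|\Ball^m|e^{-\pi t^2}}{\Gamma(t_0)}\le\Big(\frac{\varrho(t)}t\Big)^m.
\]
Thus $\Phi$ is a diffeomorphism whose smallest singular value is the radial one. The product of the $m$ smallest is the left side, which is at least $|\Ball^m|e^{-\pi t^2}$. For an ellipsoid, compose with $\operatorname{diag}(\ell_1,\dots,\ell_n)$, which multiplies every $m$-dimensional volume by at least $\ell_1\cdots\ell_m$.

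Now apply Theorem~\ref{thm:lower} with $\Theta_l$ in place of $\Theta$, and let $t_0\to\infty$. Since $\Sq_i^Q\Theta_l\lambda=\Sq_i^{Q+l}\Theta\lambda$, we find for every $l\ge1$ that
\[
\liminf_{Q\to\infty}2^{-Q(1-k/m)}\omega(\Sq_i^Q\Theta\lambda;\Omega)\ge W_m(\Omega)^{k/m}\,2^{-l(1-k/m)}\omega((\Theta\lambda)^{2^l};I^m).
\]
By Lemma~\ref{lem:weyl}, the right side tends to $a_\Theta W_m(\Omega)^{k/m}$ as $l\to\infty$. This proves Theorem~\ref{thm:general}. When $\Theta$ is the identity, \eqref{eq:LMN} and Lemma~\ref{lem:weyl} give $a_\Theta=a(m,k)$, and Theorem~\ref{thm:main} follows.
\end{proof}

\end{document}
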